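# The Liouville property and amenability without null sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaimanovich proved that a measured groupoid carrying a fibrewise Liouville invariant Markov operator is amenable, and he proved a topological analogue for locally compact groupoids. We prove a version with no topology in the hypothesis and no null set in the conclusion. If a standard Borel groupoid with a Haar system is Liouville for each quasi-invariant measure separately, then a single sequence of Borel systems of probability measures is asymptotically invariant at every arrow. Equivalently, measurewise amenability implies Borel amenability. In particular, every measure-hyperfinite countable Borel equivalence relation is Borel amenable, the transfinite amenability hierarchy of Jackson, Kechris and Louveau collapses to its first level, and Borel amenability of such relations is closed under increasing unions.

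## 1. Introduction

### 1.1. Setting

Let $G$ be a nonempty standard Borel groupoid with unit space $X$, source and target maps $s,t$, and fibres $G^x=t^{-1}(x)$. A *Haar system* is a Borel family of nonzero measures $\lambda^x$ on $G^x$ such that $g\lambda^{s(g)}=\lambda^{t(g)}$ for all $g$, and such that $G$ is a union of Borel sets $A_1,A_2,\dots$ with $\sup_x\lambda^x(A_k)<\infty$. A probability measure $\mu$ on $X$ is *quasi-invariant* if the class of $\mu\circ\lambda=\int\lambda^x\,d\mu(x)$ is invariant under inversion.

For a Borel family $\theta=(\theta^x)$ of probability measures on the fibres, its *defect* is
$$D_\theta(g)=\|g\theta^{s(g)}-\theta^{t(g)}\|\in[0,2],$$
where $\|\cdot\|$ is the total variation norm. Convergence in measure for a $\sigma$-finite measure means convergence in measure for an equivalent probability measure.

- $(G,\lambda,\mu)$ is *amenable* if there are such families $\theta_n$ with $\theta_n^x\ll\lambda^x$ and $D_{\theta_n}\to0$ in $\mu\circ\lambda$-measure ([AR], [Ka, §2.2]).
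- $(G,\lambda)$ is *measurewise amenable* if this holds for every quasi-invariant $\mu$.
- $G$ is *Borel amenable* if there are such families $\theta_n$ with $D_{\theta_n}(g)\to0$ for **every** $g\in G$ [Re]. For countable Borel equivalence relations this is the *1-amenability* of [JKL].

An *invariant Markov operator* $P$ is given by a Borel family of transition probabilities $P_h$ on $G^{t(h)}$, $h\in G$, with $P_{gh}=gP_h$. It is *Liouville on the fibre* $G^x$ if $\lambda^xP\ll\lambda^x$ and every $f\in L^\infty(G^x,\lambda^x)$ with $Pf=f$ is constant. The measured groupoid $(G,\lambda,\mu)$ is *Liouville* if some invariant Markov operator is Liouville on $\mu$-almost every fibre.

### 1.2. The best previous results

**Measured groupoids.** Kaimanovich proved that Liouville measured groupoids are amenable [Ka, Theorem 4.2]. He conjectured the converse, which was proved by Chu and Li [CL] and by Bühler and Kaimanovich [BK].

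**Locally compact groupoids with a continuous Haar system.** Kaimanovich obtained topological amenability from one operator with continuous densities that is Liouville on every fibre [Ka, Theorem 6.1]. Chu and Li also proved the topological analogue of his conjecture. For $\sigma$-compact groupoids, Renault showed that topological and Borel amenability coincide [Re]. Kranz [Kr] recently showed that both are equivalent to measurewise amenability, removing the hypothesis of countable orbits from [AR, Theorem 3.3.7].

**Borel groupoids.** Here less was known, even for countable equivalence relations. For continuous actions of countable groups on Polish spaces, measurewise amenability gives approximate invariance on compact sets [FKSV, Appendix A]. This yields Borel amenability when the space is $\sigma$-compact. Under the Continuum Hypothesis, measurewise amenable countable relations have universally measurable invariant means [Ke1].

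Jackson, Kechris and Louveau [JKL] introduced a hierarchy of $\alpha$-amenability properties, $1\le\alpha<\omega_1$, with
$$\text{hyperfinite}\Rightarrow1\text{-amenable}\Rightarrow2\text{-amenable}\Rightarrow\cdots\Rightarrow\text{measure-hyperfinite}.$$
Whether this hierarchy is strict is recorded as open in [TT] (October 2026).

### 1.3. New results

**Theorem A.** *Let $G$ be a standard Borel groupoid with a Haar system $\lambda$. The following are equivalent.*

(a) *$(G,\lambda,\mu)$ is Liouville for every quasi-invariant $\mu$.*

(b) *$(G,\lambda)$ is measurewise amenable.*

(c) *$G$ is Borel amenable.*

*In (c) one can take $\theta_n^x\ll\lambda^x$ for all $n$ and $x$.*

The equivalence of (a) and (b) is the known result recalled above. What is new is that they imply (c). In (a), the operator may depend on $\mu$ in an arbitrary way, and it need only be Liouville almost everywhere.

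Combined with Renault's theorem, Theorem A contains [Ka, Theorem 6.1] and the second countable Hausdorff case of Kranz's theorem. Unlike those results, it needs no compactness of any kind. The proof is in ZFC.

We deduce Theorem A from a statement about $G$-spaces. Let $Y$ be a standard Borel $G$-space with fibres $Y^x$, $x\in X$. Suppose it carries a Borel family of probability measures $\kappa^x$ on $Y^x$ with $g\kappa^{s(g)}\sim\kappa^{t(g)}$ for all $g$. A *system* is a Borel family of probability measures $\theta^x\ll\kappa^x$. Defects, invariant Markov operators on $Y$, and the Liouville property on $(Y^x,\kappa^x)$ are defined as before.

**Theorem B.** *Assume:*

(H) *for every quasi-invariant $\mu$ there are systems $\theta_n$ with $D_{\theta_n}\to0$ in $\mu\circ\lambda$-measure.*

*Then there are systems $\theta_n$ with $D_{\theta_n}(g)\to0$ for every $g\in G$.*

*Hypothesis (H) holds if, for every quasi-invariant $\mu$, some invariant Markov operator on $Y$ is Liouville on $\mu$-almost every fibre.*

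A countable Borel equivalence relation is *measure-hyperfinite* if every probability measure has a conull Borel set on which the relation is hyperfinite.

**Corollary C.** *For a countable Borel equivalence relation $E$, the following are equivalent:*

(i) *$E$ is 1-amenable;*

(ii) *$E$ is $\alpha$-amenable for some countable ordinal $\alpha\ge1$;*

(iii) *$E$ is measure-hyperfinite.*

*Moreover, the union of an increasing sequence of 1-amenable relations is 1-amenable. In particular, this holds for an increasing sequence of hyperfinite relations.*

**Corollary D.** *Let a locally compact second countable group $H$ act in a Borel way on a standard Borel space $X$. Suppose the action groupoid is amenable for every quasi-invariant measure. Then there are Borel maps $\eta_n:X\to\operatorname{Prob}(H)$ such that, for every $x\in X$,*
$$\|h\eta_n(x)-\eta_n(hx)\|\to0$$
*uniformly for $h$ in compact subsets of $H$.*

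### 1.4. Method and credits

The main obstacle is diagonalization. Pointwise convergence is not metrizable, so an iterated limit over systems $\theta_{j,n}$ cannot simply be replaced by a limit along $j=j(n)$. The index $j$ may have to depend on the unit $x$, and this dependence can destroy approximate invariance.

We instead average over all $j\le L_n(x)$, where $L_n$ tends to infinity slowly and varies by a negligible proportion along orbits. This diagonal principle (Section 4) is the new ingredient. It makes the best achievable defect behave like a capacity. The proof of Choquet's capacitability theorem [Ch] then reduces the problem to compact sets.

On compact sets we use the classical Hahn–Banach convexity argument, as in [AR] and [Re]. Lemma 2 and the first half of Lemma 3 are Kranz's averaging argument [Kr, Lemma B], adapted to Borel $G$-spaces. We include their proofs.

## 2. Preliminaries

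We use the following standard facts.

- Integrating a jointly Borel function against a Borel family of measures gives a Borel function.
- Defects are Borel, since total variation can be computed on a countable generating algebra.
- Every system has a Borel density: $\theta^x=q\kappa^x$ for one Borel function $q\ge0$ on $Y$.
- If $\sigma\ll\tau$ are probability measures, then $\sigma(B)\to0$ uniformly as $\tau(B)\to0$. In particular, convergence in $\tau$-measure implies convergence in $\sigma$-measure.
- Uniformly bounded nonnegative functions on a probability space tend to $0$ in measure exactly when their integrals tend to $0$.

Fix a Borel family of probability measures $\rho^x\sim\lambda^x$. For example, normalize $w\lambda^x$, where
$$w=\sum_{k\ge1}2^{-k}\Big(1+\sup_x\lambda^x(A_k)\Big)^{-1}\mathbf 1_{A_k}.$$
Then $g\rho^{s(g)}\sim\rho^{t(g)}$ for every $g$, and $\mu\circ\rho\sim\mu\circ\lambda$ for every $\mu$.

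For $x\in X$ define probability measures
$$\mu_x=s_*\rho^x\ \text{ on }X,\qquad \tau_x=\mu_x\circ\rho\ \text{ on }G.$$
Let $\sigma_x$ be the image of $\rho^x\otimes\rho^x$ under $(a,b)\mapsto a^{-1}b$. Note that $t_*\sigma_x=t_*\tau_x=\mu_x$.

**Lemma 1.** *The measure $\sigma_x$ is invariant under inversion and equivalent to $\tau_x$. For every probability measure $\nu$ on $X$, the measure $\nu'=\int\mu_x\,d\nu(x)$ is quasi-invariant.*

*Proof.* Inversion corresponds to exchanging $a$ and $b$. For Borel $B\subseteq G$,
$$\sigma_x(B)=\int(a^{-1}\rho^x)(B)\,d\rho^x(a),\qquad \tau_x(B)=\int\rho^{s(a)}(B)\,d\rho^x(a).$$
Since $a^{-1}\rho^x\sim\rho^{s(a)}$ for every $a\in G^x$, these vanish together. Finally, $\nu'\circ\rho=\int\tau_x\,d\nu(x)$ is equivalent to the inversion-invariant measure $\int\sigma_x\,d\nu(x)$. ∎

We say that Borel functions $F_n$ on $G$ tend to $0$ *orbitwise* if, for every $x\in X$, they tend to $0$ in $\tau_x$-measure. By Lemma 1 one may equally use $\sigma_x$.

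## 3. Averaging

For a system $\theta$ put
$$(S\theta)^x=\int a\theta^{s(a)}\,d\rho^x(a).$$
This is again a system, because $a\theta^{s(a)}\ll\kappa^x$ for all $a\in G^x$.

**Lemma 2.** *Fix $x\in X$. If $D_{\theta_n}\to0$ in $\tau_x$-measure, then $D_{S\theta_n}(g)\to0$ for every $g\in G^x$.*

*Proof.* For $g\in G^x$ we have $g(S\theta)^{s(g)}=\int b\theta^{s(b)}\,d(g\rho^{s(g)})(b)$. For $a,b\in G^x$ we have $\|b\theta^{s(b)}-a\theta^{s(a)}\|=D_\theta(a^{-1}b)$. Hence
$$D_{S\theta}(g)\le\iint D_\theta(a^{-1}b)\,d\rho^x(a)\,d(g\rho^{s(g)})(b).\tag{1}$$
By Lemma 1, $D_{\theta_n}(a^{-1}b)\to0$ in $\rho^x\otimes\rho^x$-measure. The measure in (1) is equivalent to $\rho^x\otimes\rho^x$, and the integrands are bounded by $2$. So the right side of (1), with $\theta=\theta_n$, tends to $0$. ∎

**Lemma 3.** *Assume (H). There is a countable set $\Theta$ of systems such that*
$$\inf_{\theta\in\Theta}\int D_\theta\,dm=0$$
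*for every Borel probability measure $m$ on $G$.*

*Proof.* Fix a countable algebra generating the Borel sets of $Y$. For each strictly positive, rational-valued simple function $\varphi$ over this algebra, put
$$\theta_\varphi^x=\frac{\varphi\kappa^x}{\int\varphi\,d\kappa^x}.$$
Let $\Theta$ be the set of these systems. Fix $m$ and $\varepsilon>0$.

We first find a good system, not necessarily in $\Theta$. Let $\nu=t_*m$. Applying (H) to the quasi-invariant measure $\nu'$ gives systems $\theta_n$ with
$$\int\Big(\int D_{\theta_n}\,d\tau_x\Big)\,d\nu(x)=\int D_{\theta_n}\,d(\nu'\circ\rho)\to0.$$
Along a subsequence, the inner integral tends to $0$ for $\nu$-almost every $x$. By Lemma 2, $D_{S\theta_n}\to0$ $m$-almost everywhere along that subsequence. So some system $\theta$ satisfies $\int D_\theta\,dm<\varepsilon$.

Now write $\theta^x=q\kappa^x$ and put $\xi=s_*m+t_*m$. The functions $\varphi$ above are dense in the positive cone of $L^1(Y,\xi\circ\kappa)$. Choose one with $\int|\varphi-q|\,d(\xi\circ\kappa)<\varepsilon$. Then
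$$\delta(x):=\|\theta_\varphi^x-\theta^x\|\le\Big|1-\int\varphi\,d\kappa^x\Big|+\int|\varphi-q|\,d\kappa^x\le2\int|\varphi-q|\,d\kappa^x.$$
Since $D_{\theta_\varphi}\le D_\theta+\delta\circ s+\delta\circ t$, we get
$$\int D_{\theta_\varphi}\,dm<\varepsilon+\int\delta\,d\xi<3\varepsilon.\qquad∎$$

## 4. The diagonal principle

Hypothesis (H) is not used in this section.

**Lemma 4 (slowly varying minorants).** *Let $J_n:X\to\{1,2,\dots\}$ be Borel, and suppose $J_n\to\infty$ in $\mu_x$-measure for every $x$. Then there are Borel functions $L_n:X\to\{1,2,\dots\}$ such that:*

1. *$L_n\le J_n$ everywhere;*
2. *$L_n\to\infty$ in $\mu_x$-measure for every $x$;*
3. *$|L_n\circ s-L_n\circ t|\,/\,(L_n\circ t)\to0$ orbitwise.*

*Proof.* Let $R$ be the Markov operator on bounded Borel functions on $X$ given by
$$Ru(x)=\int u(s(g))\,d\rho^x(g)=\int u\,d\mu_x.$$
Put $v_n=2^{-J_n}\in(0,\tfrac12]$. By hypothesis $Rv_n\to0$ pointwise. By bounded convergence, $R^kv_n\to0$ pointwise for each $k\ge1$.

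Form the resolvent
$$u_n=\sum_{k\ge0}2^{-k}R^kv_n.$$
It satisfies
$$v_n\le u_n\le1,\qquad Ru_n=2(u_n-v_n)\le2u_n.$$
Also $Ru_n=\sum_{k\ge0}2^{-k}R^{k+1}v_n\to0$ pointwise, so $u_n\to0$ in $L^1(\mu_x)$ for every $x$.

Define
$$\ell_n=-\log_2u_n\in[0,J_n],\qquad L_n=\max(1,\lceil\ell_n\rceil).$$
Properties 1 and 2 follow, and $0\le L_n-\ell_n\le1$.

To prove property 3, let $C>0$ and put
$$B_{n,C}=\{g:\ell_n(t(g))-\ell_n(s(g))>C\}.$$
For every $y\in X$, Markov's inequality gives
$$\rho^y(B_{n,C})=\rho^y\{g:u_n(s(g))>2^Cu_n(y)\}\le\frac{Ru_n(y)}{2^Cu_n(y)}\le2^{1-C}.$$
Fix $x$. Integrating over $y$ gives $\tau_x(B_{n,C})\le2^{1-C}$ for all $n$. Since $\sigma_x\ll\tau_x$, it follows that $\sup_n\sigma_x(B_{n,C})\to0$ as $C\to\infty$.

The measure $\sigma_x$ is invariant under inversion, so the same holds for the sets $B_{n,C}^{-1}$, in which $s$ and $t$ are exchanged. Therefore
$$\lim_{C\to\infty}\ \sup_n\ \sigma_x\{|L_n\circ s-L_n\circ t|>C+1\}=0.$$
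Thus the numerator in property 3 is bounded in $\sigma_x$-probability. The denominator tends to infinity in $\sigma_x$-measure, by property 2 and $t_*\sigma_x=\mu_x$. Hence the quotient tends to $0$ in $\sigma_x$-measure. ∎

Let $\mathcal F$ be the set of Borel functions $f:G\to[0,2]$ for which there are systems $\theta_n$ with
$$(D_{\theta_n}-f)_+\to0\quad\text{orbitwise}.$$
We record two properties of this set.

(F1) If $f:G\to[0,2]$ is Borel and $f\ge D_\theta$ for some system $\theta$, then $f\in\mathcal F$. (Take a constant sequence.)

(F2) If $0\in\mathcal F$, then there are systems whose defects tend to $0$ at every arrow. (Apply Lemma 2 at every $x$.)

**Proposition 5 (diagonal principle).** *If $f_1,f_2,\ldots\in\mathcal F$, then the pointwise upper limit $f=\limsup_jf_j$ belongs to $\mathcal F$.*

*Proof.* Let $(\theta_{j,n})_n$ witness $f_j\in\mathcal F$, and put
$$e_{j,n}=(D_{\theta_{j,n}}-f_j)_+,\qquad \bar e_{j,n}(y)=\int e_{j,n}\,d\rho^y\in[0,2].$$
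For fixed $j$ and $x$,
$$\int\bar e_{j,n}\,d\mu_x=\int e_{j,n}\,d\tau_x\to0.\tag{2}$$

Let $J_n(y)$ be the largest $k\in\{1,\dots,n\}$ such that $\bar e_{j,n}(y)\le2/k$ for all $j\le k$. The value $k=1$ always qualifies, and $J_n$ is Borel. For $n\ge k$,
$$\{J_n<k\}\subseteq\bigcup_{j\le k}\{\bar e_{j,n}>2/k\}.$$
So (2) shows that $J_n\to\infty$ in $\mu_x$-measure for every $x$. Take $L_n$ from Lemma 4 and define systems
$$\theta_n^y=\frac1{L_n(y)}\sum_{j=1}^{L_n(y)}\theta_{j,n}^y.$$

Fix $g\in G$, and write $k=L_n(t(g))$ and $l=L_n(s(g))$. Then
$$g\theta_n^{s(g)}-\theta_n^{t(g)}=\Big(\frac1l\sum_{j\le l}g\theta_{j,n}^{s(g)}-\frac1k\sum_{j\le k}g\theta_{j,n}^{s(g)}\Big)+\frac1k\sum_{j\le k}\big(g\theta_{j,n}^{s(g)}-\theta_{j,n}^{t(g)}\big).$$
The norm of the first bracket is at most the $\ell^1$-distance between the uniform distributions on $\{1,\dots,l\}$ and $\{1,\dots,k\}$. That distance is $2|k-l|/\max(k,l)$. Using $D_{\theta_{j,n}}\le f_j+e_{j,n}$, we obtain
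$$(D_{\theta_n}(g)-f(g))_+\le\frac{2|k-l|}{k}+\frac1k\sum_{j\le k}e_{j,n}(g)+\Big(\frac1k\sum_{j\le k}f_j(g)-f(g)\Big)_+.\tag{3}$$
Call the three terms $\mathrm I_n(g)$, $\mathrm{II}_n(g)$ and $\mathrm{III}_n(g)$. Fix $x\in X$. We show that each tends to $0$ in $\tau_x$-measure.

For $\mathrm I_n$ this is property 3 of Lemma 4.

For $\mathrm{II}_n$, note that on a fibre $G^y$ the integer $k=L_n(y)$ is constant and at most $J_n(y)$. By the definition of $J_n$,
$$\int\mathrm{II}_n\,d\rho^y=\frac1k\sum_{j\le k}\bar e_{j,n}(y)\le\frac2{J_n(y)}.$$
Hence $\int\mathrm{II}_n\,d\tau_x\le\int(2/J_n)\,d\mu_x\to0$.

For $\mathrm{III}_n$, put
$$r_K=\sup_{k\ge K}\Big(\frac1k\sum_{j\le k}f_j-f\Big)_+.$$
The upper limit of the Cesàro means of a bounded sequence is at most the upper limit of the sequence. So $r_K\downarrow0$ pointwise. For every $K$,
$$\int\mathrm{III}_n\,d\tau_x\le\int r_K\,d\tau_x+2\mu_x\{L_n<K\}.$$
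Let $n\to\infty$ and then $K\to\infty$. The right side tends to $0$.

By (3), the systems $\theta_n$ witness $f\in\mathcal F$. ∎

## 5. Proof of Theorem B

Assume (H). For an arbitrary subset $A\subseteq G$ define
$$c(A)=\inf_{f\in\mathcal F}\ \sup_{g\in A}f(g),$$
with $\sup\emptyset=0$. We will show that $c(G)=0$.

**Step 1: increasing unions.** *If $A_1\subseteq A_2\subseteq\cdots$ are subsets of $G$ and $c(A_j)\le\varepsilon$ for all $j$, then $c(\bigcup_jA_j)\le\varepsilon$.*

Choose $f_j\in\mathcal F$ with $f_j\le\varepsilon+1/j$ on $A_j$. The function $\limsup_jf_j$ is at most $\varepsilon$ on the union, and it belongs to $\mathcal F$ by Proposition 5.

**Step 2: parametrization.** Let $\Theta$ be the countable set from Lemma 3. There is a Polish topology on $G$, generating its Borel structure, in which the Borel map
$$g\mapsto(D_\theta(g))_{\theta\in\Theta}\in[0,2]^\Theta$$
is continuous [Ke2, Theorem 13.11]. The groupoid operations need not be continuous in this topology.

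Every nonempty Polish space is a continuous image of the Baire space [Ke2, Theorem 7.9]. So there is a Borel surjection $\Phi:\mathbb N^{\mathbb N}\to G$ such that $D_\theta\circ\Phi$ is continuous for every $\theta\in\Theta$.

Let $\mathcal C$ be the set of finite convex combinations of the functions $D_\theta$, $\theta\in\Theta$. For convex weights $a_i$ we have $D_{\sum a_i\theta_i}\le\sum a_iD_{\theta_i}$. Hence $\mathcal C\subseteq\mathcal F$ by (F1).

**Step 3: compact sets.** *For every nonempty compact $K\subseteq\mathbb N^{\mathbb N}$ and every $\varepsilon>0$, some $f\in\mathcal C$ satisfies $f\circ\Phi<\varepsilon$ on $K$.*

Otherwise, the convex set $\{f\circ\Phi|_K:f\in\mathcal C\}$ of nonnegative functions misses the open ball of radius $\varepsilon$ about $0$ in $C(K,\mathbb R)$. The Hahn–Banach and Riesz theorems then give a signed measure $\zeta$ on $K$ of norm $1$ with $\int f\circ\Phi\,d\zeta\ge\varepsilon$ for all $f\in\mathcal C$.

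These functions are nonnegative, so the same inequality holds with $|\zeta|$ in place of $\zeta$. The probability measure $m=\Phi_*|\zeta|$ contradicts Lemma 3.

**Step 4: $c(G)=0$.** Suppose that $c(G)>\varepsilon>0$. We choose integers $k_1,k_2,\dots$ such that the sets
$$Z_j=\{z\in\mathbb N^{\mathbb N}:z_i\le k_i\text{ for }1\le i\le j\}$$
satisfy $c(\Phi(Z_j))>\varepsilon$ for all $j\ge0$.

For $j=0$ this holds because $\Phi$ is onto. Given $Z_j$, the set $\Phi(Z_j)$ is the increasing union over $k$ of the sets $\Phi(Z_j\cap\{z_{j+1}\le k\})$. By Step 1, one of these has $c$-value greater than $\varepsilon$. This gives $k_{j+1}$.

The set $K=\bigcap_jZ_j$ is nonempty and compact. By Step 3 there is $f\in\mathcal C$ such that the open set $U=\{f\circ\Phi<\varepsilon\}$ contains $K$.

We claim that $Z_j\subseteq U$ for some $j$. If not, choose $z^{(j)}\in Z_j\setminus U$ for every $j$. Since $z^{(j)}_i\le k_i$ whenever $j\ge i$, a subsequence converges coordinatewise to a point of $K$. This is impossible, because the complement of $U$ is closed and disjoint from $K$.

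For such a $j$ we have $f<\varepsilon$ on $\Phi(Z_j)$. As $f\in\mathcal F$, this gives $c(\Phi(Z_j))\le\varepsilon$, a contradiction.

**Step 5: conclusion.** By Step 4 there are $f_j\in\mathcal F$ with $f_j\le1/j$ on $G$. Proposition 5 gives $0\in\mathcal F$, and (F2) proves the first assertion of Theorem B.

**The Liouville hypothesis implies (H).** This is Kaimanovich's argument. We use the following 0–2 law ([De]; see [Ka, (4.3)]). If a Markov operator $P$ on $L^\infty(Z,m)$ is Liouville, then
$$\Big\|\frac1n\sum_{k=0}^{n-1}(\beta_1-\beta_2)P^k\Big\|\to0$$
for all probability measures $\beta_1,\beta_2\ll m$.

Let $\mu$ be quasi-invariant. Let $P$ be an invariant Markov operator on $Y$ that is Liouville on $Y^x$ for all $x$ outside a Borel $\mu$-null set $N$. Define systems by
$$\theta_n^x=\frac1n\sum_{k=0}^{n-1}\kappa^xP^k\quad(x\notin N),\qquad\theta_n^x=\kappa^x\quad(x\in N).$$
If $s(g),t(g)\notin N$, then invariance of $P$ and the 0–2 law give
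$$D_{\theta_n}(g)=\Big\|\frac1n\sum_{k=0}^{n-1}\big(g\kappa^{s(g)}-\kappa^{t(g)}\big)P^k\Big\|\to0.$$
By quasi-invariance, these arrows form a $\mu\circ\lambda$-conull set. So (H) holds. ∎

## 6. Proofs of Theorem A and the corollaries

### Proof of Theorem A

Take $Y=G$ with the left translation action, and $\kappa=\rho$. Then (H) is exactly (b). Theorem B gives (a)⇒(b)⇒(c), with absolutely continuous families in (c).

For (c)⇒(b), replace a Borel family $\theta$ of probability measures by
$$\tilde\theta^x=\int a\rho^{s(a)}\,d\theta^x(a)\ll\lambda^x.$$
Since $g\tilde\theta^{s(g)}=\int a\rho^{s(a)}\,d(g\theta^{s(g)})(a)$, we have $D_{\tilde\theta}\le D_\theta$. Pointwise convergence implies convergence in measure, so (b) follows.

Finally, (b)⇒(a) is the theorem of [CL] and [BK] that every amenable measured groupoid is Liouville. ∎

### Proof of Corollary C

Regard $E$ as a groupoid and take $Y=E$, $\kappa=\rho$. By the Lusin–Novikov theorem, the counting measures form a Haar system. A system is a Borel assignment of a probability vector $\theta^x$ on the class $[x]_E$ to each $x$, and $D_\theta(x,y)=\|\theta^x-\theta^y\|_1$.

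*(i)⇔(iii).* For a quasi-invariant measure, $E$ is amenable if and only if it is hyperfinite on a conull Borel set [CFW]. Every probability measure $\nu$ is absolutely continuous with respect to the quasi-invariant measure $\nu'$ of Lemma 1, because $\mu_x(\{x\})>0$. So (iii) is equivalent to measurewise amenability, and Theorem A applies.

*(i)⇔(ii).* Only (ii)⇒(i) needs proof. We recall the definition from [JKL, Definitions 2.11 and 2.12]. The filter $\mathrm{Fr}_1$ is the cofinite filter. For $\alpha>1$, after identifying $\mathbb N$ with $\mathbb N^2$, a set belongs to $\mathrm{Fr}_\alpha$ if its $j$-th section belongs to $\mathrm{Fr}_{\alpha_j}$ for all but finitely many $j$. Here $\alpha_j=\alpha-1$ if $\alpha$ is a successor, and $\alpha_j\uparrow\alpha$ if $\alpha$ is a limit. The relation $E$ is $\alpha$-amenable if there are systems $\theta_i$ with $D_{\theta_i}\to0$ pointwise along $\mathrm{Fr}_\alpha$.

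From the definition of the filters,
$$\limsup_{(j,n)\to\mathrm{Fr}_\alpha}D_{\theta_{j,n}}=\limsup_{j\to\infty}\ \limsup_{n\to\mathrm{Fr}_{\alpha_j}}D_{\theta_{j,n}}.$$
By (F1), Proposition 5 and induction on $\alpha$, the upper limit along $\mathrm{Fr}_\alpha$ of any sequence of defects belongs to $\mathcal F$. So (ii) gives $0\in\mathcal F$, and (F2) gives (i).

*Increasing unions.* Let $E=\bigcup_jE_j$, with the $E_j$ increasing and 1-amenable. Systems for $E_j$ are also systems for $E$. Hence $f_j=2\cdot\mathbf 1_{E\setminus E_j}$ belongs to $\mathcal F$. Since $\limsup_jf_j=0$, Proposition 5 and (F2) show that $E$ is 1-amenable. ∎

### Proof of Corollary D

Write the arrows of the action groupoid as $(hx,h,x)$. Identify $G^x=\{(x,k,k^{-1}x):k\in H\}$ with $H$. Arrows then act by left translation, and left Haar measure gives a Haar system. Take every $\rho^x$ equal to one probability measure $\rho_0$ equivalent to Haar measure.

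Let $\theta_n$ be the systems given by Theorem A, and put $\eta_n(x)=(S\theta_n)^x$. Fix $x$. Applying (1) to $g=(x,h^{-1},hx)$ gives
$$\|h\eta_n(x)-\eta_n(hx)\|\le\int\psi_n\,d(h^{-1}\rho_0),\qquad\psi_n(b)=\int D_{\theta_n}(a^{-1}b)\,d\rho^x(a).$$
Here $0\le\psi_n\le2$ and $\psi_n\to0$ pointwise. So $\psi_n$, as a functional on $L^1(H)$, tends to $0$ uniformly on norm-compact sets. When $h$ ranges over a compact subset of $H$, the measures $h^{-1}\rho_0$ form such a set. ∎

### Further consequences

1. Two open problems, "does Borel amenability imply hyperfiniteness?" and "does measure-hyperfiniteness imply hyperfiniteness?" (see [NV, §1]), are equivalent. A positive answer to the first would also show that increasing unions of hyperfinite relations are hyperfinite.

2. Naryshkin and Vaccaro proved that a treeable, Borel bounded, 1-amenable relation is hyperfinite [NV]. By Corollary C, every treeable, Borel bounded, measure-hyperfinite relation is hyperfinite.

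3. Tserunyan and Tucker-Drob proved that if $F\subseteq E$ is 1-amenable and Borel 1-coamenable in $E$, then $E$ is 2-amenable [TT]. By Corollary C, $E$ is 1-amenable.

## 7. Limits of the result

**The Haar system is needed.** Without a Haar system, one can still require that $\inf_\theta\int D_\theta\,dm=0$ for every probability measure $m$ on $G$, where $\theta$ ranges over all Borel families of probability measures. This does not imply Borel amenability, even for the abelian Polish group $G=\mathbb Z^{\mathbb N}$.

To check the condition, note that any $m$ gives mass greater than $1-\varepsilon$ to some box $\prod_i[-k_i,k_i]$. Let $\theta$ be the product of the uniform measures on $\{1,\dots,N_i\}$, where $\sum_i2k_i/N_i<\varepsilon$. Then $D_\theta<\varepsilon$ on the box, so $\int D_\theta\,dm<3\varepsilon$.

On the other hand, let $(\theta_n)$ be any sequence of probability measures on $G$. Choose integers $b_i\ge0$ with $\theta_n\{z:|z_i|>b_i\}<1/i$ for all $n\le i$, and put $g=(2b_i+1)_i$. For $i\ge n$, the set $\{z:|z_i|\le b_i\}$ has $\theta_n$-measure greater than $1-1/i$ and $g\theta_n$-measure less than $1/i$. Hence $D_{\theta_n}(g)=2$ for every $n$.

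**What remains open.** We do not prove that Borel amenable relations are hyperfinite. Nor do we prove that the conditions of Theorem A yield a single Borel invariant Markov operator that is Liouville on every fibre. That statement would be the everywhere version of Kaimanovich's conjecture for Borel groupoids.

## References

[AR] C. Anantharaman-Delaroche and J. Renault, *Amenable Groupoids*, Monographies de L'Enseignement Mathématique 36, Geneva, 2000.

[BK] T. Bühler and V. A. Kaimanovich, *Amenability of groupoids and asymptotic invariance of convolution powers*, arXiv:2005.13752.

[CFW] A. Connes, J. Feldman and B. Weiss, *An amenable equivalence relation is generated by a single transformation*, Ergodic Theory Dynam. Systems 1 (1981), 431–450.

[Ch] G. Choquet, *Theory of capacities*, Ann. Inst. Fourier 5 (1954), 131–295.

[CL] C.-H. Chu and X. Li, *Amenability, Reiter's condition and Liouville property*, J. Funct. Anal. 274 (2018); arXiv:1412.1517.

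[De] Y. Derriennic, *Lois « zéro ou deux » pour les processus de Markov. Applications aux marches aléatoires*, Ann. Inst. H. Poincaré Sect. B 12 (1976), 111–129.

[FKSV] J. Frisch, A. S. Kechris, F. Shinko and Z. Vidnyánszky, *Realizations of countable Borel equivalence relations*, arXiv:2109.12486.

[JKL] S. Jackson, A. S. Kechris and A. Louveau, *Countable Borel equivalence relations*, J. Math. Log. 2 (2002), 1–80.

[Ka] V. A. Kaimanovich, *Amenability and the Liouville property*, Israel J. Math. 149 (2005), 45–85; arXiv:math/0402352.

[Ke1] A. S. Kechris, *Amenable versus hyperfinite Borel equivalence relations*, J. Symbolic Logic 58 (1993), 894–907.

[Ke2] A. S. Kechris, *Classical Descriptive Set Theory*, Graduate Texts in Mathematics 156, Springer, 1995.

[Kr] J. Kranz, *Topological and measurewise amenability for locally compact groupoids*, arXiv:2611.10010.

[NV] P. Naryshkin and A. Vaccaro, *Hyper-u-amenability and hyperfiniteness of treeable equivalence relations*, arXiv:2507.07891.

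[Re] J. Renault, *Topological amenability is a Borel property*, Math. Scand. 117 (2015), 5–30; arXiv:1302.0636.

[TT] A. Tserunyan and R. Tucker-Drob, *Amenable subrelations of treeable equivalence relations and applications to anti-treeability*, arXiv:2610.32038.
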